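\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\title{Finite summability and primeness of von Neumann factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
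\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\rd}{\mathrm{d}}

\begin{document}
\maketitle

\begin{abstract}
We show that finite summability of a Fredholm module, and hence of a twisted spectral triple, restricts the underlying von Neumann algebra. Let $A$ be an exact $C^*$-algebra without amenable traces, weakly dense in a $\mathrm{II}_1$ factor $M$. If a non-zero $K$-homology class of $A$ has a finitely summable representative in a normal representation of $M$, then $M$ is prime and full. Nothing is assumed about the smooth subalgebra. We deduce that many product groups and mapping class groups admit no such representative, and that for exact groups Peterson's primeness theorem extends from $\ell^2$-cohomology to $\ell^p$-cohomology. The proof uses a non-linear flow in place of a completely positive deformation.
\end{abstract}

\tableofcontents

\parskip=6pt
\parindent=0pt

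\section*{Introduction}

Finite summability is the notion of finite dimension in non-commutative geometry. For spectral triples it is very restrictive. Connes \cite{C89} proved that it produces a hypertrace, which excludes purely infinite algebras and the reduced $C^*$-algebras of non-amenable groups. Bounded Fredholm modules escape this obstruction \cite{EN,GM}, and so do the twisted spectral triples of Connes and Moscovici \cite{CM}.

Goffeng, Mesland and Rennie \cite{GMR} discuss the hope that twisting restores finite summability for such algebras. They show that a finitely summable, Lipschitz regular twisted spectral triple can be dampened to an ordinary $\mathrm{Li}_1$-summable one, and that in special cases the process can be reversed. This leaves a basic question. What takes the place of Connes' obstruction? In other words, what must an algebra look like if it carries a finitely summable twisted spectral triple with non-trivial index theory?

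The difficulty is that the smooth subalgebra is one of the unknowns. Puschnigg's theorem on higher rank lattices \cite{Pus} shows that there are obstructions, but it requires the commutators with the group elements themselves to be summable. An arbitrary dense subalgebra need not contain any non-trivial group element, and the relations of the group are then of no direct use. Little is known in this generality; see the introduction of \cite{DGL}.

We find an obstruction in the von Neumann algebra, where it cannot depend on the smooth subalgebra. We work with Fredholm modules whose Hilbert space is built from the GNS space of a trace, such as a multiple of the regular representation of a group.

\subsection*{Main results}

Let $M$ be a finite von Neumann algebra with separable predual and $A\subseteq M$ a weakly dense unital $C^*$-subalgebra. We call a Fredholm module over $A$ \emph{normal} if its representation extends to a normal representation of $M$. A $\mathrm{II}_1$ factor is \emph{prime} if it is not a tensor product of two $\mathrm{II}_1$ factors, and \emph{full} if it does not have property Gamma. We assume that $A$ has no amenable trace, which is the situation in which Connes' obstruction applies.

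\begin{mainthm}\label{one}
Let $M$ be a $\mathrm{II}_1$ factor and $A\subseteq M$ a weakly dense unital $C^*$-subalgebra without amenable traces. Suppose that a non-zero class in $K^*(A)$ is represented by a finitely summable normal Fredholm module, for instance by the phase of a finitely summable, Lipschitz regular twisted spectral triple. Then $M$ is full. If $A$ is exact, then $M$ is prime.
\end{mainthm}

This is part of Theorem \ref{primefull}. It follows from Theorem \ref{malnormal}, which shows for exact $A$ that every non-amenable subfactor with diffuse relative commutant lies in a proper malnormal subalgebra of $M$. The same theorem gives non-existence results that hold for every choice of smooth subalgebra and every twist.

\begin{mainthm}\label{two}
Let $\Gamma$ be a countable exact group generated by two or more infinite subgroups $\Lambda_0,\Lambda_1,\dots$. Assume that $\Lambda_0$ is non-amenable and that each $\Lambda_k$, $k\geq1$, commutes with some $\Lambda_j$, $j<k$. Then every finitely summable normal Fredholm module over $C^*_r(\Gamma)\subseteq L\Gamma$ is a compact perturbation of a degenerate one.
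\end{mainthm}

Theorem \ref{two} is proved as Theorem \ref{chain}. It applies to $\Ft\times\Ft$, to $\Ft\times\Z$, and to the mapping class groups of closed surfaces of genus at least two. In particular, among normal cycles the dampening of \cite{GMR} cannot in general be reversed, even up to $K$-homology (Example \ref{li}). Read in the other direction, the obstruction is a criterion for primeness.

\begin{mainthm}\label{three}
Let $\Gamma$ be a countable, exact, non-amenable group with $H^1(\Gamma,\ell^p\Gamma)\neq0$ for some $1<p<\infty$. Then $L^\infty(X)\rtimes\Gamma$ is prime for every free ergodic measure preserving action on a standard probability space. If $\Gamma$ has infinite conjugacy classes, then $L\Gamma$ is prime.
\end{mainthm}

This appears as Theorem \ref{lp}. The closest earlier result is the $L^2$-rigidity theorem of Peterson \cite{Pe} on closable derivations into the Hilbert--Schmidt operators. It gives the statement about $L\Gamma$ for $p=2$, without exactness. See \cite{KW} for recent non-tracial extensions. Other routes to primeness are Ozawa's solidity theorem \cite{Oz}, Popa's spectral gap argument \cite{Po07}, and the methods for negatively curved groups in \cite{CS,CTY,Neg}. These already cover the standard examples of groups with $\ell^p$-cohomology, such as hyperbolic groups \cite{BP,Pul}. What is new in Theorem \ref{three} is that the cohomology alone suffices.

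Peterson's proof uses the completely positive semigroup generated by the derivation. Such a deformation cannot detect the case $p>2$ in general, because hyperbolic groups with property (T) have $\ell^p$-cohomology for large $p$. We use instead the gradient flow of the convex function
\[
y\mapsto\|[F,y]\|_p
\]
on the unit ball of $M$. It is a non-commutative total variation flow with an obstacle. We test its variational inequality against three elements, and find that unitaries which almost commute with a non-amenable subalgebra are uniformly close to smooth elements (Proposition \ref{smoothing}). The rest of the proof turns this estimate into an exact commutation relation.

Our results do not cover all Fredholm modules. Subsection \ref{hyp} shows that normality cannot be dropped from Theorem \ref{two}, nor finiteness of $M$ from Theorem \ref{one}. We do not know whether exactness can be removed for $p>2$. It is used only in Lemma \ref{approx}.

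\section{Fredholm modules over finite von Neumann algebras}

In this section we fix the setting and construct the averaging maps through which non-amenability enters. Hilbert spaces are separable, subalgebras and representations are unital, and tensor products of operators carry the minimal norm.

\subsection{Twisted spectral triples and their phases}

\begin{defn}
A {\bf Fredholm module} $(H,F)$ over $A$ is a representation of $A$ on $H$ and a bounded operator $F=F^*$ such that $F^2-1$ and all $[F,a]$ are compact. In the even case $H$ is graded, $A$ is even and $F$ is odd. The module is {\bf finitely summable} if, for some $p<\infty$, we have $[F,a]\in\Lc^p(H)$ for all $a$ in some dense $*$-subalgebra $\A\subseteq A$. It is {\bf degenerate} if $F^2=1$ and $F$ commutes with $A$.
\end{defn}

A compact perturbation of a degenerate module represents $0\in K^*(A)$.

Let $(\A,H,D,\sigma)$ be a Lipschitz regular weakly twisted spectral triple in the sense of \cite{GMR}. Thus $\A$ preserves $\Dom(D)$, and $[D,a]_\sigma=Da-\sigma(a)D$ and $[|D|,a]_\sigma$ are bounded for $a\in\A$. As in \cite{CM,GMR}, the phase $F=\sgn(D)$ satisfies
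\[
|D|[F,a]=[D,a]_\sigma-[|D|,a]_\sigma F\quad\text{on }\Dom(D).
\]
So if $(1+|D|)^{-1}\in\Lc^p(H)$, then $[F,a]\in\Lc^p(H)$ for all $a\in\A$. All our results on Fredholm modules therefore apply to these twisted triples, and the twist will play no further role.

\subsection{Set up}\label{setup}

The following data are fixed until the end of Section \ref{straight}.
\begin{itemize}
\item $M$ is a von Neumann algebra with separable predual and a faithful normal tracial state $\tau$. We write $\|x\|_\tau=\tau(x^*x)^{1/2}$, and $M_1$ for the unit ball in operator norm.
\item $\Nc\subseteq\B(H)$ is an injective von Neumann algebra with a faithful normal semifinite trace $\Tr$. For $2\leq p<\infty$ we put $\|T\|_p=\Tr(|T|^p)^{1/p}$ and $\Lc^p=\{T\in\Nc:\|T\|_p<\infty\}$.
\item $M$ acts on $H$ by a normal $*$-homomorphism $M\to\Nc$, which we omit from the notation.
\item $F\in\Nc$ is self-adjoint, and $\Sc=\{x\in M:[F,x]\in\Lc^p\}$.
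\item $A\subseteq M$ is a weakly dense $C^*$-subalgebra in which $A\cap\Sc$ is norm dense.
\end{itemize}
The reader may take $\Nc=\B(H)$ except in Subsection \ref{lpsec}. The condition $p\geq2$ is harmless, since $\Lc^p$ increases with $p$.

The $*$-algebra $\Sc$ is closed under the holomorphic functional calculus. On bounded sets the function $\|\cdot\|_p$ is lower semicontinuous for the weak operator topology, because it is a supremum of absolute values of normal functionals.

\subsection{Averaging maps}

An {\bf amenable trace} on a unital $C^*$-algebra $B\subseteq\B(K)$ is the restriction of a state on $\B(K)$ that is invariant under conjugation by the unitaries of $B$. This does not depend on the faithful representation \cite[Section 6.2]{BO}. A $\mathrm{II}_1$ factor has an amenable trace if and only if it is injective \cite{C76}. The algebras $C^*_r(\Lambda)$ and $L\Lambda$ have one if and only if $\Lambda$ is amenable. The following lemma is standard and goes back to \cite{C76}.

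\begin{lemma}\label{gap}
If $B$ has no amenable trace, there are unitaries $u_1,\dots,u_m\in B$ with $\|\sum_iu_i\otimes\bar u_i\|<m$.
\end{lemma}

\begin{proof}
Suppose not, and take unitaries $u_1=1,u_2,\dots,u_m$. There are unit Hilbert--Schmidt operators $S_k$ on $K$ with $\|\sum_iu_iS_ku_i^*\|_2\to m$. Hence $\|u_iS_ku_i^*-S_k\|_2\to0$ for each $i$. Any cluster point of the states $T\mapsto\Tr(S_k^*TS_k)$ is invariant under $u_1,\dots,u_m$. By compactness some state is invariant under all unitaries of $B$, a contradiction.
\end{proof}

\begin{defn}
An {\bf averaging map of rate} $\rho$ is a map
\[
\Phi(T)=\frac1{2m}\sum_{i=1}^m\big(a_iTa_i^*+a_i^*Ta_i\big),
\]
where $a_i\in M_1\cap\Sc$ and $\|\frac1m\sum_ia_i\otimes\bar a_i\|^{2/p}\leq\rho$. We let it act on both $M$ and $\Nc$.
\end{defn}

\begin{lemma}\label{avg}
An averaging map of rate $\rho$ preserves $M_1$ and extends to a self-adjoint contraction on $L^2(M,\tau)$. It satisfies $\|\Phi(T)\|_p\leq\rho\|T\|_p$ for $T\in\Lc^p$, and
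\begin{equation}\label{contract}
\|[F,\Phi(y)]\|_p\leq\rho\|[F,y]\|_p+C_\Phi,\qquad y\in M_1\cap\Sc,
\end{equation}
where $C_\Phi=\frac2m\sum_i\|[F,a_i]\|_p$.
\end{lemma}

\begin{proof}
The first assertion holds because $x\mapsto axa^*$ and $x\mapsto a^*xa$ are adjoint on $L^2(M,\tau)$. The map $T\mapsto\sum_ia_iTa_i^*$ has norm at most $\|\sum_ia_i\otimes\bar a_i\|$ on $L^2(\Nc,\Tr)$. For $\Nc=\B(H)$ this is the identification of $\Lc^2$ with $H\otimes\bar H$, and in general it is semidiscreteness of injective algebras \cite{C76}, \cite[Section 9.3]{BO}. As $\Phi$ is a contraction on $\Nc$, interpolation gives the bound on $\Lc^p$. Finally, by the Leibniz rule $[F,\Phi(y)]-\Phi([F,y])$ has $p$-norm at most $C_\Phi$.
\end{proof}

We consider von Neumann subalgebras $P\subseteq M$ satisfying one of two conditions:
\begin{enumerate}
\item[a)] $A$ is exact and $P$ has no amenable trace;
\item[b)] $A$ has no amenable trace and $P=M$.
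\end{enumerate}
In case a) the algebra $P$ may contain no smooth elements other than scalars. We follow Ozawa \cite{Oz} in using local reflexivity to pass from $P$ to $A$.

\begin{lemma}\label{approx}
Assume a) or b). There are $\rho<1$ and unitaries $u_1,\dots,u_m\in P$ such that for every $\eta>0$ there is an averaging map of rate $\rho$ with $\|a_i-u_i\|_\tau\leq\eta$ for all $i$. In case b) we can take $a_i=u_i$.
\end{lemma}

\begin{proof}
Assume a). Choose $u_i\in P$ by Lemma \ref{gap}, and choose $\rho$ with $\|\frac1m\sum_iu_i\otimes\bar u_i\|^{2/p}<\rho<1$. Identify $M$ with a direct summand of $A^{**}$ and let $E\subseteq A^{**}$ be the operator system generated by the $u_i$. Exact $C^*$-algebras are locally reflexive, by a theorem of Kirchberg \cite[Chapter 9]{BO}. This means that there is a net of completely positive contractions $\phi_\lambda:E\to A$ converging ultraweakly, pointwise, to the inclusion.

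In particular $\phi_\lambda(u_i)\to u_i$ weakly in $M$. Since $u_i$ is unitary,
\[
\|\phi_\lambda(u_i)-u_i\|_\tau^2\leq2-2\,\mathrm{Re}\,\tau(u_i^*\phi_\lambda(u_i))\to0.
\]
Complete contractivity gives $\|\sum_i\phi_\lambda(u_i)\otimes\overline{\phi_\lambda(u_i)}\|\leq\|\sum_iu_i\otimes\bar u_i\|$. Take $\lambda$ large, and let $a_i\in A\cap\Sc$ be a contraction sufficiently close in norm to $\phi_\lambda(u_i)$.

Assume b). The unitaries of $A\cap\Sc$ are norm dense in those of $A$, since $a(a^*a)^{-1/2}\in A\cap\Sc$ for invertible $a\in A\cap\Sc$. So Lemma \ref{gap} holds for $A$ with $u_i\in A\cap\Sc$.
\end{proof}

The rate $\rho$ does not depend on $\eta$. We have no control over the growth of $C_\Phi$ as $\eta\to0$, and we will need none.

\section{The total variation flow}

If $w\in M_1\cap\Sc$ and $\Phi(w)=w$, then \eqref{contract} gives $\|[F,w]\|_p\leq C_\Phi/(1-\rho)$. This is the familiar argument for the vanishing of the first cohomology of a product of groups; see \cite{BMV} and \cite[Section 3]{Pe}. In this section we prove a version in which $w$ is neither smooth nor exactly fixed.

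\subsection{Construction of the flow}

Regard $L^2(M,\tau)$ as a real Hilbert space with inner product $\langle x,y\rangle=\mathrm{Re}\,\tau(y^*x)$. Define
\[
\E(y)=\begin{cases}\|[F,y]\|_p,&y\in M_1\cap\Sc,\\ +\infty,&\text{otherwise.}\end{cases}
\]

\begin{lemma}
The function $\E$ is convex, even and lower semicontinuous. The closure of $\{\E<\infty\}$ is $M_1$.
\end{lemma}

\begin{proof}
Convexity and evenness are clear. The ball $M_1$ is closed in $L^2(M,\tau)$. If $y_n\to y$ in $(M_1,\|\cdot\|_\tau)$, then $[F,y_n]\to[F,y]$ boundedly and weakly, so $\E(y)\leq\liminf\E(y_n)$. The last assertion is Kaplansky's density theorem.
\end{proof}

We use the following classical result.

\begin{thm}[{\cite[Th\'eor\`emes 3.1 and 3.2]{Bre}}]\label{brezis}
Let $\E$ be a convex, lower semicontinuous function from a real Hilbert space to $[0,\infty]$, and let $w$ be in the closure of $\{\E<\infty\}$. There is a continuous path $(w_s)_{s\geq0}$ with $w_0=w$, locally Lipschitz for $s>0$, such that $\E(w_s)$ is finite and non-increasing for $s>0$ and such that for almost every $s$
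\begin{equation}\label{evi}
\langle\dot w_s,w_s-z\rangle\leq\E(z)-\E(w_s)\qquad\text{for all }z.
\end{equation}
\end{thm}

In our case the path stays in $M_1$. This is the purpose of the obstacle in the definition of $\E$. The Leibniz rule needs a bound in operator norm, and for $p\neq2$ we have no maximum principle to supply one.

\subsection{Smoothing almost invariant unitaries}

\begin{prop}\label{smoothing}
Let $\Phi$ be an averaging map of rate $\rho<1$, let $w\in M$ be unitary and let $t>0$. Put
\[
I=\frac{\frac12\|w-\Phi(w)\|_\tau+C_\Phi t}{1-\rho}.
\]
Then there is $y\in M_1\cap\Sc$ with $\|[F,y]\|_p\leq I/t$ and $\|w-y\|_\tau\leq3I^{1/4}$.
\end{prop}

\begin{proof}
Let $(w_s)$ be the path of Theorem \ref{brezis}. We show that $y=w_t$ works, using three choices of $z$ in \eqref{evi}. Each function of $s$ that we differentiate is continuous on $[0,t]$ and locally Lipschitz on $(0,t]$, so the resulting inequalities can be integrated over $[0,t]$.

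\emph{Step 1: the flow spends little energy.} Let $V(x)=\frac12\langle x,x-\Phi(x)\rangle$. By Lemma \ref{avg}, $V\geq0$ and its gradient is $x-\Phi(x)$. Taking $z=\Phi(w_s)$ and using \eqref{contract},
\[
\frac{\rd}{\rd s}V(w_s)=\langle\dot w_s,w_s-\Phi(w_s)\rangle\leq C_\Phi-(1-\rho)\E(w_s).
\]
Since $V(w)\leq\frac12\|w-\Phi(w)\|_\tau$, integration gives
\begin{equation}\label{energy}
\int_0^t\E(w_s)\,\rd s\leq I.
\end{equation}
As $\E(w_s)$ is non-increasing, $\E(w_t)\leq I/t$.

\emph{Step 2: the flow stays close to the unitary group.} Let $G(x)=\tau((1-x^*x)^2)$. If $x$ and $x+h$ lie in $M_1$, then
\[
G(x+h)-G(x)=4\langle h,xx^*x-x\rangle+O(\|h\|_\tau^2),
\]
with an absolute constant. Indeed, every remaining term is the trace of a product of bounded elements, at least two of which are $h$ or $h^*$. So the chain rule applies to $G(w_s)$.

Take $z=\frac12(3w_s-w_sw_s^*w_s)$. The function $r\mapsto\frac12(3r-r^3)$ maps $[0,1]$ into itself, so $z\in M_1$. By the Leibniz rule $\E(z)\leq3\E(w_s)$. Therefore
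\[
\frac{\rd}{\rd s}G(w_s)=8\langle\dot w_s,w_s-z\rangle\leq16\,\E(w_s).
\]
Since $G(w)=0$, Equation \eqref{energy} gives $G(w_t)\leq16I$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{normloss}
1-\|w_t\|_\tau^2=\tau(1-w_t^*w_t)\leq4I^{1/2}.
\end{equation}

\emph{Step 3: the flow moves little.} Here we use the argument of Bruck \cite{Bru} for even functions. For $s<t$ take $z=-w_t$. Then
\[
\frac12\frac{\rd}{\rd s}\|w_s+w_t\|_\tau^2\leq\E(w_t)-\E(w_s)\leq0,
\]
so $\|w+w_t\|_\tau^2\geq4\|w_t\|_\tau^2$. The parallelogram law and \eqref{normloss} give
\[
\|w-w_t\|_\tau^2=2+2\|w_t\|_\tau^2-\|w+w_t\|_\tau^2\leq2-2\|w_t\|_\tau^2\leq8I^{1/2}.\qedhere
\]
\end{proof}

A sequence of unitaries $w_n\in M$ is {\bf $P$-central} if $\|[w_n,x]\|_\tau\to0$ for all $x\in P$.

\begin{thm}\label{uniform}
Assume a) or b), and let $(w_n)$ be $P$-central. For every $\varepsilon>0$ there are $R<\infty$ and $y_n\in M_1\cap\Sc$ such that for all large $n$
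\[
\|w_n-y_n\|_\tau\leq\varepsilon\quad\text{and}\quad\|[F,y_n]\|_p\leq R.
\]
\end{thm}

\begin{proof}
Take $\rho$ and $u_i$ from Lemma \ref{approx}. Choose $\eta>0$ with $3(3\eta/(1-\rho))^{1/4}\leq\varepsilon$, and let $\Phi$ be the corresponding averaging map. We have
\[
\|a_iw_na_i^*-w_n\|_\tau\leq2\eta+\|[u_i,w_n]\|_\tau,
\]
and likewise with $a_i^*$ in place of $a_i$. So $\|w_n-\Phi(w_n)\|_\tau\leq4\eta$ for large $n$. Apply Proposition \ref{smoothing} with $t=\eta/(1+C_\Phi)$. Then $I\leq3\eta/(1-\rho)$, and we can take $R=3(1+C_\Phi)/(1-\rho)$.
\end{proof}

\section{From approximate to exact commutation}\label{straight}

We now use Theorem \ref{uniform} to replace $F$ by an operator that commutes with $P$. The replacement differs from $F$ by an operator that is compact in a weak sense, which we describe first.

\subsection{Operators vanishing at infinity}

The following seminorm is a version of those used in \cite{Oz10,DKP}. Put
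\[
H_1=\{\xi\in H:\|x\xi\|\leq\|x\|_\tau\text{ for all }x\in M\},\qquad
\|T\|_{\infty,1}=\sup_{\xi,\zeta\in H_1}|\langle T\xi,\zeta\rangle|.
\]
The set $H_1$ is invariant under $M_1$, and its span is dense in $H$. To see the latter, let $\xi\in H$ and write $\langle x\xi,\xi\rangle=\tau(xh)$ with $0\leq h\in L^1(M,\tau)$. The vectors $\chi_{[0,k]}(h)\xi$ lie in $k^{1/2}H_1$ and converge to $\xi$.

The seminorm is lower semicontinuous for the weak operator topology. A bounded sequence that tends to $0$ in $\|\cdot\|_{\infty,1}$ tends to $0$ weakly. For $a,b,x\in M$ and $T\in\Nc$,
\begin{equation}\label{semi}
\|aTb\|_{\infty,1}\leq\|a\|\,\|T\|_{\infty,1}\|b\|,\qquad
\max\big(\|Tx\|_{\infty,1},\|xT\|_{\infty,1}\big)\leq\|T\|\,\|x\|_\tau.
\end{equation}

\begin{defn}
Let $\V$ be the closure of $\Lc^p$ in $\Nc$ for the seminorm $\|\cdot\|_{\infty,1}$. A sequence of unitaries $w_n\in M$ {\bf escapes} if $Kw_n\to0$ strongly for every $K\in\Lc^p$.
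\end{defn}

If $\Nc=\B(H)$, then $\V$ contains the compact operators, and a sequence escapes exactly when it tends weakly to $0$. In that case every diffuse subalgebra of $M$ contains an escaping sequence, namely the powers of a Haar unitary.

\begin{lemma}\label{vanish}
The space $\V$ is an $M$-bimodule with the following properties.
\begin{enumerate}
\item $[F,x]\in\V$ for every $x\in M$.
\item If $T\in\V$ and $(w_n)$ escapes, then $w_n^*Tw_n\to0$ weakly.
\item If $T\in\V$ commutes with an escaping sequence, then $T=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality in \eqref{semi} shows that $\V$ is a bimodule. The second gives $\|[F,x-y]\|_{\infty,1}\leq2\|F\|\|x-y\|_\tau$, and item 1 follows because $\Sc$ is $\|\cdot\|_\tau$-dense in $M$. For $K\in\Lc^p$ and $\xi,\zeta\in H_1$ we have
\[
|\langle Tw_n\xi,w_n\zeta\rangle|\leq\|T-K\|_{\infty,1}+\|Kw_n\xi\|.
\]
This proves item 2, and item 3 is a special case.
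\end{proof}

\subsection{The rigidity theorem}

\begin{thm}\label{rigid}
Assume a) or b), and let $(w_n)$ be an escaping $P$-central sequence. Let $F_0$ be the weak limit of $w_n^*Fw_n$ along a free ultrafilter $\omega$. Then $F_0$ commutes with $P$, and $F_0-F\in\V$.
\end{thm}

\begin{proof}
For $x\in P$,
\[
[w_n^*Fw_n,x]=w_n^*[F,x]w_n+w_n^*F[w_n,x]+[w_n^*,x]Fw_n.
\]
The first term tends weakly to $0$ by Lemma \ref{vanish}, and the other two do so by \eqref{semi}. Hence $[F_0,x]=0$.

Given $\varepsilon>0$, take $R$ and $y_n$ from Theorem \ref{uniform}, and write
\[
w_n^*Fw_n-F=w_n^*[F,y_n]+w_n^*[F,w_n-y_n].
\]
For large $n$ the first term has operator norm at most $2\|F\|$ and $p$-norm at most $R$. Its weak limit $K$ along $\omega$ therefore lies in $\Lc^p$. The second term has seminorm at most $2\|F\|\varepsilon$ by \eqref{semi}. Thus $\|F_0-F-K\|_{\infty,1}\leq2\|F\|\varepsilon$, and $\varepsilon$ was arbitrary.
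\end{proof}

We call a von Neumann subalgebra $N\subseteq M$ {\bf malnormal} if it contains every unitary $u\in M$ for which $uNu^*\cap N$ is diffuse. Such an algebra contains the normaliser, and so the relative commutant, of each of its diffuse subalgebras.

\begin{thm}\label{malnormal}
Let $\Nc=\B(H)$. Assume a) or b), and suppose that some $P$-central sequence tends weakly to $0$. Let $F_0$ be as in Theorem \ref{rigid} and put $N=\{x\in M:[F_0,x]=0\}$.
\begin{enumerate}
\item $N$ is a malnormal von Neumann subalgebra containing $P$.
\item If $N=M$ and $A$ has no amenable trace, then $F-F_0\in\Lc^p$. If moreover $(H,F)$ is a Fredholm module, then $(H,F_0)$ is degenerate.
\end{enumerate}
\end{thm}

\begin{proof}
Since $F_0$ is self-adjoint, $N$ is a von Neumann algebra, and it contains $P$. By Theorem \ref{rigid} and Lemma \ref{vanish},
\begin{equation}\label{fzero}
[F_0,x]=[F,x]+[F_0-F,x]\in\V\qquad\text{for all }x\in M.
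\end{equation}
So for a unitary $u\in M$ the operator $uF_0u^*-F_0$ lies in $\V$. It commutes with $uNu^*\cap N$. If this algebra is diffuse, Lemma \ref{vanish} gives $uF_0u^*=F_0$, that is, $u\in N$.

Now assume the hypotheses of item 2 and put $T=F-F_0\in\V$. By case b) of Lemma \ref{approx} there is an averaging map $\Psi$ of some rate $\rho'<1$ whose coefficients are unitaries $v_i\in\Sc$. Since $[T,v_i]=[F,v_i]$, we have $T-\Psi(T)\in\Lc^p$. Hence
\[
T-\Psi^k(T)=\sum_{j=0}^{k-1}\Psi^j(T-\Psi(T))
\]
converges in $\Lc^p$ as $k\to\infty$. For any $K\in\Lc^p$, Equation \eqref{semi} gives
\[
\|\Psi^k(T)\|_{\infty,1}\leq\|T-K\|_{\infty,1}+(\rho')^k\|K\|_p.
\]
Thus $\Psi^k(T)\to0$ weakly, and $T\in\Lc^p$.

If $(H,F)$ is a Fredholm module, then $F_0^2-1$ is compact and commutes with $M$. It vanishes by Lemma \ref{vanish}. In the even case $F_0$ is odd, being a weak limit of odd operators.
\end{proof}

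\begin{rmk}
The theorem of Johnson--Parrott and Popa \cite{JP,Po87} says that an operator commuting with all of $M$ modulo compacts is a compact perturbation of an element of $M'$. Item 2 reaches the same conclusion from information on a weakly dense subalgebra only.
\end{rmk}

\subsection{Primeness and fullness}

Recall that a subalgebra of $M$ is regular if its normaliser generates $M$. Theorem \ref{one} is contained in the following result.

\begin{thm}\label{primefull}
Let $M$ be a $\mathrm{II}_1$ factor and $A\subseteq M$ a weakly dense $C^*$-subalgebra without amenable traces. Suppose that $A$ has a finitely summable normal Fredholm module which is not a compact perturbation of a degenerate one. Then $M$ is full. If $A$ is exact, then $M$ and all its non-injective regular subfactors are prime and full.
\end{thm}

\begin{proof}
The factor $M$ is not injective, since otherwise $\tau|_A$ would be amenable. In each case below we find that $N=M$ in Theorem \ref{malnormal}, contradicting the hypothesis on the Fredholm module.

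Suppose that $M$ is not full. Then there is an $M$-central sequence of unitaries of trace zero. Its weak cluster points are central and have trace zero, so it tends weakly to $0$. Condition b) holds, and $N\supseteq P=M$.

Now let $A$ be exact and let $M_0\subseteq M$ be a non-injective regular subfactor. If $M_0$ is not full, the same reasoning with $P=M_0$ and condition a) gives $N\supseteq M_0$. If $M_0=P\mathbin{\bar\otimes}Q$ for $\mathrm{II}_1$ factors $P$ and $Q$, then one of them, say $P$, is not injective. The powers of a Haar unitary in $Q$ are $P$-central and tend weakly to $0$. So $N\supseteq P$, and malnormality gives $N\supseteq Q$. In both cases $N$ contains the diffuse algebra $M_0$, hence its normaliser, hence $M$.
\end{proof}

\section{Groups and examples}

We now prove Theorems \ref{two} and \ref{three}, and then test the hypotheses on examples.

\subsection{Groups with commuting subgroups}

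Theorem \ref{two} is the case $A=C^*_r(\Gamma)$ of the next result.

\begin{thm}\label{chain}
Let $\Gamma$ be a countable group generated by two or more infinite subgroups $\Lambda_0,\Lambda_1,\dots$, where $\Lambda_0$ is non-amenable and each $\Lambda_k$, $k\geq1$, commutes with some $\Lambda_j$, $j<k$. Let $A\subseteq L\Gamma$ be any weakly dense exact $C^*$-subalgebra without amenable traces. Then every finitely summable normal Fredholm module over $A$ is a compact perturbation of a degenerate one.
\end{thm}

\begin{proof}
The algebra $P=L\Lambda_0$ satisfies a). A sequence of distinct elements of $\Lambda_1$ is $P$-central and tends weakly to $0$. The algebra $N$ of Theorem \ref{malnormal} contains $L\Lambda_0$. Each $L\Lambda_j$ is diffuse, so by malnormality and induction $N$ contains every $L\Lambda_k$. Hence $N=L\Gamma$, and item 2 of Theorem \ref{malnormal} applies.
\end{proof}

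\begin{ex}
Theorem \ref{two} applies to the following groups.
\begin{enumerate}
\item A non-amenable direct product of two infinite exact groups.
\item The mapping class group of a closed orientable surface of genus at least $2$, which is exact by \cite{Ham}. Let $\Lambda_0$ be generated by the Dehn twists about two curves meeting once. Let the other $\Lambda_k$ be the cyclic groups generated by all Dehn twists, beginning with a curve disjoint from those two. They can be ordered as required because the curve graph is connected.
\item The right-angled Artin group of a finite connected graph that is not complete. It is linear, hence exact by \cite{GHW}. Some vertex $v$ has two non-adjacent neighbours. Let these generate $\Lambda_0$, and continue with the cyclic vertex groups, beginning with $v$.
\end{enumerate}
\end{ex}

\subsection{Primeness from $\ell^p$-cohomology}\label{lpsec}

Theorem \ref{three} follows from the next result, in which $X$ may be a point.

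\begin{thm}\label{lp}
Let $\Gamma$ be a countable, exact, non-amenable group with $H^1(\Gamma,\ell^q\Gamma)\neq0$ for some $1<q<\infty$. Let $\Gamma$ act on a standard probability space $X$, preserving the measure. If $M=L^\infty(X)\rtimes\Gamma$ is a factor, then it is prime.
\end{thm}

\begin{proof}
Suppose that $M=P\mathbin{\bar\otimes}Q$ with $P$ and $Q$ of type $\mathrm{II}_1$. As $\Gamma$ is non-amenable, we may assume that $P$ is not injective. We show that $H^1(\Gamma,\ell^q\Gamma)=0$.

Put $B=L^\infty(X)$, $H=L^2(M,\tau)$ and $p=\max(2,q)$. Let $E_B$ be the conditional expectation onto $B$ and $e_B$ the corresponding projection on $H$. The basic construction $\Nc=\langle M,e_B\rangle\cong\B(\ell^2\Gamma)\mathbin{\bar\otimes}B$ is injective, and has the trace $\Tr(xe_By)=\tau(xy)$. The algebra $A=B\rtimes_r\Gamma$ is exact \cite[Section 10.2]{BO}, so $P$ satisfies a).

We claim that a sequence of unitaries escapes if
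\begin{equation}\label{popa}
\|E_B(aw_nb)\|_\tau\to0\qquad\text{for all }a,b\in M.
\end{equation}
Since $\Lc^2$ is norm dense in $\Lc^p$, it suffices to show that $\|Kw_nb\hat1\|=\|Kw_nbe_B\|_2$ tends to $0$ for $K\in\Lc^2$ and $b\in M$. The span of $Me_BM$ is dense in $L^2(\Nc,\Tr)$, so we may take $K=ce_Ba$. Then $\|Kw_nbe_B\|_2\leq\|c\|\,\|E_B(aw_nb)\|_\tau$, which proves the claim.

Condition \eqref{popa} holds for $w_n=u_{g_n}$ when $g_n\to\infty$ in $\Gamma$. By Popa's intertwining theorem \cite[Theorem 2.1 and Corollary 2.3]{Po06}, a subalgebra of $M$ contains a sequence satisfying \eqref{popa} unless one of its non-zero corners embeds into a corner of $B$. Since $B$ is abelian, both $P$ and $Q$ contain escaping sequences.

Write $(sf)(g)=f(s^{-1}g)$. Let $f:\Gamma\to\R$ be bounded, with $sf-f\in\ell^q\Gamma$ for all $s\in\Gamma$. The projections $e_g=u_ge_Bu_g^*$ are mutually orthogonal, have trace $1$ and commute with $B$. So $F=\sum_gf(g)e_g\in\Nc$ commutes with $B$, and $\|[F,u_s]\|_p=\|sf-f\|_{\ell^p}<\infty$. We are therefore in the situation of Subsection \ref{setup}.

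Apply Theorem \ref{rigid} to an escaping sequence in $Q$. For $x\in Q$ the operator $[F_0,x]$ lies in $\V$, as in \eqref{fzero}, and it commutes with $P$. By Lemma \ref{vanish} it is zero. Thus $F_0$ commutes with $M$. With $c=\langle F_0\hat1,\hat1\rangle$, Lemma \ref{vanish} now gives
\[
f(g)-c=\langle u_g^*(F-F_0)u_g\hat1,\hat1\rangle\to0\qquad\text{as }g\to\infty.
\]
By Kesten's theorem and interpolation, there is a finitely supported probability measure $\mu$ on $\Gamma$ whose convolution operator has norm less than $1$ on $\ell^q\Gamma$. Then $\mu^kh\to0$ uniformly for every $h\in c_0(\Gamma)$. Telescoping as in the proof of Theorem \ref{malnormal}, we obtain
\begin{equation}\label{solve}
f-c=(1-\mu)^{-1}(f-\mu f)\in\ell^q\Gamma.
\end{equation}

Finally, let $\beta:\Gamma\to\ell^q\Gamma$ be any cocycle, which we may assume real. Then $\beta(s)=sf-f$ for the function $f(g)=\beta(g^{-1})(1)$. Let $f_k=\max(-k,\min(k,f))$. By dominated convergence $sf_k-f_k\to\beta(s)$ in $\ell^q\Gamma$. So $h_k=(1-\mu)^{-1}(f_k-\mu f_k)$ converges to some $h\in\ell^q\Gamma$. By \eqref{solve}, $f_k-h_k$ is constant. Hence $\beta(s)=sh-h$, and $\beta$ is a coboundary.
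\end{proof}

\subsection{The hypotheses}\label{hyp}

\begin{ex}[Logarithmic summability is not enough]\label{li}
Let $V$ and $E$ be the sets of vertices and edges of the Cayley tree of $\Ft$. For $v\neq1$ let $e(v)$ be the edge at $v$ pointing towards $1$, as in \cite{JV}. On the graded space $\ell^2V\oplus\ell^2E$ put
\[
D\delta_1=0,\qquad D\delta_v=|v|\delta_{e(v)},\qquad D\delta_{e(v)}=|v|\delta_v.
\]
This is a normal spectral triple of index $1$. It is $\mathrm{Li}_1$-summable, meaning that $\mathrm{e}^{-s|D|}$ is of trace class for large $s$. The commutators of $\sgn(D)$ with the group are finitely supported matrices, so the exponentiation procedure of \cite{GMR} turns it into a finitely summable weakly twisted spectral triple. Theorem \ref{one} then recovers the primeness of $L\Ft$.

The product of this triple with itself is normal, $\mathrm{Li}_1$-summable and of index $1$. By Theorem \ref{two}, its class in $K^0(C^*_r(\Ft\times\Ft))$ contains no normal, finitely summable, Lipschitz regular twisted spectral triple on any dense subalgebra. The same holds for its product with the Dirac operator of the circle. That product represents a Pimsner--Voiculescu boundary class, here for the trivial action of $\Z$.
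\end{ex}

\begin{ex}[Normality is needed]
Pull back the Fredholm module $\sgn(D)$ of Example \ref{li} along $C^*_r(\Ft\times\Z)\to C^*_r(\Ft)$. The result is finitely summable and has index $1$, although $\Ft\times\Z$ satisfies the hypotheses of Theorem \ref{two}.
\end{ex}

\begin{ex}[The factor must be finite]
The algebra $B=C(\partial\Ft)\rtimes\Ft$ is nuclear and has no tracial state. By \cite{GM,GMR} it has a finitely summable odd Fredholm module $(K,2\Pi-1)$ with non-zero class, where $\Pi$ is a projection. Let $M_0\subseteq\B(H_0)$ be any factor with a separable, weakly dense, exact $C^*$-subalgebra $A_0$. The algebra
\[
A=B\otimes1+\K(K)\otimes A_0
\]
is exact, has no tracial state, and is weakly dense in $\B(K)\mathbin{\bar\otimes}M_0$. For a rank one projection $e$ on $H_0$, the operator $2\Pi\otimes e-1$ defines a finitely summable Fredholm module over $A$. Its class is non-zero, as one sees by restricting to $B$. Taking $M_0=L(\Ft\times\Ft)$ shows that Theorem \ref{one} does not extend to infinite factors.
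\end{ex}

\end{document}
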